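\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ee}{\mathbf{e}}
\title{Class field towers and modular values of hypergeometric curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a non-abelian theorem of Kronecker--Weber type for an arbitrary number field $K$. Let $\ell$ be a prime and $k=K(\mu_{\ell^\infty})$. Evaluate the Siegel modular functions of $\ell$-power level at the period matrices of the hypergeometric curves
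\[
w^{\ell^j}=z(z-1)(z-\lambda_1)\cdots(z-\lambda_n),\qquad \lambda_i\in k .
\]
Our main theorem says that these values generate exactly the maximal pro-$\ell$ extension of $k$, and that $n$ parameters suffice for the extensions of nilpotency class $n$. In particular the field they generate contains the whole $\ell$-class field tower of $K$. The proof rests on a Hasse principle for multilinear relations among the differences of points on a line, which we prove by the circle method.
\end{abstract}

\section{Introduction}

Hilbert's twelfth problem asks for analytic functions whose special values generate the abelian extensions of a number field. The Hilbert class field is only the first floor of a tower, and we treat the following non-abelian form of the problem:
``For an arbitrary number field $K$ and a prime $\ell$, obtain all $\ell$-extensions of $K$ from values of modular functions attached to hypergeometric integrals.''

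(a) Shimura \cite{Shi} generates the Hilbert class field of a CM field, over that of its real subfield, by singular values on a Shimura curve. Nagano and Shiga \cite{NS} made his function explicit when the unit group is a triangle group. It is then the Schwarz inverse of a Gauss hypergeometric equation. This covers finitely many real subfields. Their examples come from Koike's curves $w^5=z(z-1)(z-\lambda_1)(z-\lambda_2)$, and they ask for an arithmetic theory of the modular functions of Appell's $F_1$ type.

Non-abelian extensions appear in the work of Ihara \cite{Iha} and Anderson and Ihara \cite{AI}. They study the field cut out by the Galois action on the pro-$\ell$ fundamental group of a punctured line. For $\mathbf{P}^1-\{0,1,\infty\}$ they asked whether this field is as large as its ramification permits. That is true for odd regular $\ell$, by Sharifi \cite{Sha} and Brown \cite{Bro}. On the motivic side, Kupers, Rudenko and Sierra \cite{KRS} have shown that multiple polylogarithms give all mixed Tate motives over a number field.

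These results concern the whole pro-$\ell$ or unipotent fundamental group. The Jacobians of cyclic covers see only a metabelian quotient of it. Upper bounds for their division fields are known \cite{AI,RT}. We show that, when the branch points vary, these division fields already fill the maximal pro-$\ell$ extension.

(b) Let $k\subset\overline{\Q}$ be a field containing all roots of unity of $\ell$-power order, and let $k(\ell)$ be its maximal pro-$\ell$ extension. Let $\HH_n(k)$ be the field generated by the modular values of $\ell$-power level of the curves in the abstract with at most $n$ parameters (Definition \ref{df:H}). We prove the following.

(i) The field $\HH_n(k)$ lies in $k(\ell)$ and contains every $\ell$-extension of $k$ of nilpotency class at most $n$. Hence $k(\ell)=\bigcup_n\HH_n(k)$ (Theorem \ref{thm:main}).

(ii) The field $k(\ell)$ is also generated by the $\ell$-power torsion of the Jacobians of these curves. Every nilpotent extension of every number field lies in a compositum of fields of this kind (Corollary \ref{cor}).

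(iii) If a real-valued multilinear expression in the differences $a_j-a_i$ vanishes for all configurations $(a_i)$ in a totally imaginary number field, then it vanishes on every system of numbers that has the valuations of a configuration at each prime (Theorem \ref{thm:hasse}). This is the main new ingredient.

For odd $\ell$, the curves of Gauss type ($n=1$) do not suffice (Proposition \ref{prop:gauss}). So the passage to the functions of Appell and Lauricella is necessary.

We should say what is not claimed. Our points are in general not CM points, and the theorem does not single out the unramified subfields. Abelian extensions of $k$ can of course be written by radicals, so the content lies in the higher floors. We give no bound for the $\lambda_i$ needed for a given extension.

In Section 2 we define $\HH_n(k)$ and compute the Galois action on the Jacobians to first order. In Section 3 we deduce the main theorem from the Hasse principle. In Section 4 we count configurations whose differences are products of primes of equal size. In Section 5 we use this count to prove the Hasse principle. Section 6 contains examples.

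The idea of drawing relations from the many solutions of $a+b=c$ with small prime factors appears in Zagier's work on polylogarithms \cite{Zag}. Here we need the distribution of such solutions as well as their number. The theorems of \cite{Sha,Bro,KRS} are not used.

\section{Hypergeometric curves and their Galois representations}

\subsection{The field of modular values}

Fix $\ell$ and a field $k$ with $\mu_{\ell^\infty}\subset k\subset\overline{\Q}\subset\mathbf{C}$. Put $G_k=\mathrm{Gal}(\overline{\Q}/k)$ and $\zeta_N=\exp(2\pi i/N)$.

Let $r\ge2$, and let $E$ be the set of pairs $e=\{i<j\}$ in $\{0,\dots,r\}$, called \emph{edges}. For a tuple $a=(a_0,\dots,a_r)$ we put $a_e=a_j-a_i$ and call $(a_e)_{e\in E}$ its \emph{system of differences}. A \emph{configuration} in a field is a tuple of distinct elements.

For a configuration $a$ in $k$ and a power $N>1$ of $\ell$, let $C_N(a)$ be the smooth projective curve
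\[
w^N=(z-a_0)\cdots(z-a_r).
\]
Let $J_N(a)$ be its principally polarized Jacobian and $\Omega_N(a)$ a period matrix in the Siegel upper half space. Over $\mathbf{C}$ we may take $a=(0,1,\lambda_1,\dots,\lambda_{r-1})$. The periods are then Lauricella functions $F_D$ of the $\lambda_i$. For $r=2$ they are Gauss functions, and for $r=3$ Appell functions $F_1$.

\begin{df}\label{df:H}
For $M\ge3$ let $k(\Omega,M)$ be the field generated over $k$ by the values $f(\Omega)$. Here $f$ runs over the Siegel modular functions of level $M$ that have Fourier coefficients in $\Q(\zeta_M)$ and are regular at $\Omega$. We define $\HH_n(k)$ as the compositum of the fields $k(\Omega_N(a),M)$, where $N$ and $M$ are powers of $\ell$ and $a$ is a configuration in $k$ with $2\le r\le n+1$.
\end{df}

These modular functions form the function field of the moduli scheme of level $M$ over $\Q(\zeta_M)$. Hence $k(\Omega_N(a),M)$ is a field of moduli. That is, $\sigma\in G_k$ fixes it if and only if $\sigma$ acts on $J_N(a)[M]$ in the same way as some automorphism of the polarized Jacobian over $\overline{\Q}$.

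\subsection{The Burau representation of the Galois group}

For $x\in k^\times$ let $\kappa_x:G_k\to\Z_\ell$ be the Kummer character, defined by $\sigma(x^{1/N})=\zeta_N^{\kappa_x(\sigma)}x^{1/N}$. Note that $\kappa_{-1}=0$. Let $\epsilon_0,\dots,\epsilon_r$ be the standard column vectors, and put
\[
B_e=(\epsilon_j-\epsilon_i)\,{}^t(\epsilon_j-\epsilon_i)\qquad(e=\{i<j\}).
\]
Let $W\subset\Z_\ell[[T]]^{r+1}$ be the module of vectors with coordinate sum $0$, and put $t=1+T$. The following construction goes back to Ihara \cite{Iha}; see also \cite{KP}.

\begin{prop}\label{prop:burau}
For each configuration $a$ in $k$ there is a continuous representation $\rho_a:G_k\to GL_{r+1}(\Z_\ell[[T]])$ preserving $W$, with the following properties.

{\rm(i)} $\rho_a(\sigma)\equiv1-T\sum_{e}\kappa_{a_e}(\sigma)B_e\pmod{T^2}$.

{\rm(ii)} The Galois module $T_\ell J_N(a)$ is the quotient of $W/(t^N-1)W$ by a submodule killed by $t^{r+1}-1$. The element $t$ acts as a generator of the covering group.
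\end{prop}

\begin{proof}
Let $\Pi$ be the Galois group of the maximal pro-$\ell$ extension of $\overline{\Q}(z)$ unramified outside $a_0,\dots,a_r,\infty$. It is free on elements $x_0,\dots,x_r$, where $x_i$ generates the inertia group of a place $P_i$ above $a_i$. We normalize $x_i$ so that it multiplies $(z-a_i)^{1/N}$ by $\zeta_N$.

Embed the extension in the field of Puiseux series in $1/z$, and let $G_k$ act on the coefficients. Then $G_k$ acts on $\Pi$ by conjugation. It fixes the series $(z-a_j)^{1/N}$ and the $\zeta_N$, so it acts trivially on $\Pi^{ab}$. Write $\sigma P_i=g_iP_i$ with $g_i\in\Pi$. Then $\sigma x_i\sigma^{-1}=g_ix_ig_i^{-1}$.

Let $m_{ij}$ be the exponent of $x_j$ in the class of $g_i$ in $\Pi^{ab}$. For $j\ne i$, the values of $(z-a_j)^{1/N}$ at $\sigma P_i$ and at $g_iP_i$ are its value at $P_i$ multiplied by $\zeta_N^{\kappa_{a_i-a_j}(\sigma)}$ and by $\zeta_N^{-m_{ij}}$ respectively. Thus $m_{ij}=-\kappa_{a_i-a_j}(\sigma)$.

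Let $\deg:\Pi\to\Z_\ell$ send every $x_i$ to $1$. Let $\partial:\Pi\to\Z_\ell[[T]]^{r+1}$ be the Fox derivation, defined by $\partial x_i=\epsilon_i$ and $\partial(gh)=\partial g+t^{\deg g}\partial h$. Put
\[
\rho_a(\sigma)\epsilon_i=\partial(g_ix_ig_i^{-1})=t^{\deg g_i}\epsilon_i-T\,\partial g_i .
\]
Then $\partial(\sigma g\sigma^{-1})=\rho_a(\sigma)\partial g$ for all $g$, so $\rho_a$ is a representation. The coordinate sum of $\partial g$ is $(t^{\deg g}-1)/T$, so $\rho_a$ preserves $W$. Modulo $T^2$ we have
\[
\rho_a(\sigma)\epsilon_i\equiv\epsilon_i+T\sum_{j\ne i}m_{ij}(\epsilon_i-\epsilon_j),
\]
which is (i).

Let $\Pi_N$ be the kernel of $\deg$ modulo $N$. It is the pro-$\ell$ fundamental group of $C_N(a)$ minus the points above $a_0,\dots,a_r,\infty$. By the chain complex of the $N$-fold cover of a bouquet of circles, $\partial$ identifies $\Pi_N^{ab}$ with the vectors modulo $t^N-1$ whose coordinate sum is killed by $T$. This module is
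\[
W/(t^N-1)W\ \oplus\ \Z_\ell\,\partial(x_0^N).
\]
The Tate module is its quotient by the classes of the punctures, one of which is $\partial(x_0^N)$. The classes above the $a_i$ are fixed by $t$, and those above $\infty$ by $t^{r+1}$. This gives (ii).
\end{proof}

\begin{prop}\label{prop:scalar}
Let $N$ and $M$ run over the powers of $\ell$.

{\rm(i)} We have $k(\Omega_N(a),M)\subset k(J_N(a)[M])\subset k(\ell)$.

{\rm(ii)} If $\sigma\in G_k$ fixes all the fields $k(\Omega_N(a),M)$, then $\rho_a(\sigma)^{(r+2)!}$ is a scalar on $W$.
\end{prop}

\begin{proof}
(i) The image of $\rho_a$ is a pro-$\ell$ group, since $\rho_a\equiv1\pmod T$. Apply Proposition \ref{prop:burau} (ii).

(ii) Take $N$ so large that the genus is at least $2$ and $N\nmid r+1$. The polarized Jacobian has finitely many automorphisms, so $\sigma$ acts on $T_\ell J_N(a)$ as one of them. By Torelli's theorem this automorphism is $\pm\phi_*$ for an automorphism $\phi$ of the curve.

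Since $\sigma$ commutes with the covering group, so does $\phi$. Hence $\phi$ induces an automorphism of the $z$-line that permutes the $r+2$ branch points, and $\phi^{(r+2)!}$ is a covering transformation. By Proposition \ref{prop:burau} (ii), $\rho_a(\sigma)^{(r+2)!}$ is therefore a scalar on $W$ at $T=\zeta_N-1$. A nonzero element of $\Z_\ell[[T]]$ has only finitely many zeros in the open unit disc, so the assertion follows.
\end{proof}

\section{The main theorem and its reduction to a Hasse principle}

Put $G=\mathrm{Gal}(k(\ell)/k)$, with closed lower central series $G=G_1\supset G_2\supset\cdots$. Let $k^{(n)}$ be the fixed field of $G_{n+1}$.

\begin{thm}[Main Theorem]\label{thm:main}
Let $k\subset\overline{\Q}$ contain $\mu_{\ell^\infty}$. For every $n\ge1$,
\[
k^{(n)}\subset\HH_n(k)\subset k(\ell).
\]
In particular $k(\ell)=\bigcup_n\HH_n(k)$.
\end{thm}

Proposition \ref{prop:scalar} (i) and the Sylow decomposition of a nilpotent group give the following.

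\begin{cor}\label{cor}
Let $K$ be a number field.

{\rm(i)} The maximal pro-$\ell$ extension of $K(\mu_{\ell^\infty})$ is generated by the $\ell$-power torsion points of the Jacobians of the curves $w^{\ell^j}=(z-a_0)\cdots(z-a_r)$ with distinct $a_i\in K(\mu_{\ell^\infty})$. It contains the $\ell$-class field tower of $K$.

{\rm(ii)} A finite nilpotent extension $K'/K$ of class at most $n$ lies in the compositum of the fields $\HH_n(K(\mu_{\ell^\infty}))$ for $\ell\mid[K':K]$.
\end{cor}

We now state the Hasse principle. Let $L$ be a totally imaginary number field with ring of integers $\OO$.

\begin{df}
A \emph{form of degree $n$} on the group $(L^\times)^E$ is a function $P(x)=\tilde P(x,\dots,x)$, where $\tilde P$ is a real-valued function of $n$ variables that is a homomorphism in each of them. No continuity or growth condition is imposed.

A system $\alpha=(\alpha_e)$ of nonzero elements of $\OO$ is \emph{admissible} if for every prime $\fp$ there is $\beta\in\OO_\fp^{r+1}$ with $v_\fp(\beta_e)=v_\fp(\alpha_e)$ for all $e$.
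\end{df}

\begin{thm}\label{thm:hasse}
Let $r\ge2$ and $n\ge1$, and let $P$ be a form of degree $n$ on $(L^\times)^E$. If $P$ vanishes on the system of differences of every configuration in $L$, then $P(\alpha)=0$ for every admissible $\alpha$.
\end{thm}

It is proved in Sections 4 and 5.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The second inclusion is Proposition \ref{prop:scalar} (i). Suppose that some $\sigma\in G-G_{n+1}$ fixes $\HH_n(k)$. After decreasing $n$ we may assume $\sigma\in G_n$. We take $r=n+1$.

(step 1) \emph{The leading term of $\sigma$.}
Since $k\supset\mu_{\ell^\infty}$, its $\ell$-cohomological dimension is at most $1$, and $G$ is a free pro-$\ell$ group \cite[II.2.1, II.3.3]{Ser}. Take a basis $\gamma_1,\gamma_2,\dots$, finite or converging to $1$, and write $\gamma_i=1+X_i$ in $\Z_\ell[[G]]$. By Magnus's theorem,
\[
\sigma=1+\sum\xi_{i_1\dots i_n}X_{i_1}\cdots X_{i_n}+(\text{higher terms}),
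\]
where the $\xi$'s are not all zero. Define an $n$-linear map $c:(k^\times)^n\to\Z_\ell$ by
\[
c(x_1,\dots,x_n)=\sum\xi_{i_1\dots i_n}\,\kappa_{x_1}(\gamma_{i_1})\cdots\kappa_{x_n}(\gamma_{i_n}).
\]
By Kummer theory, the characters dual to the $\gamma_i$ agree with characters $\kappa_x$ modulo any given power of $\ell$. Hence $c\ne0$.

For $x\in(k^\times)^E$ put
\[
F(x)=\sum_{e_1,\dots,e_n}c(x_{e_1},\dots,x_{e_n})\,B_{e_1}\cdots B_{e_n}.
\]
Proposition \ref{prop:burau} (i) gives
\[
\rho_a(\sigma)\equiv1+(-T)^nF((a_e))\pmod{T^{n+1}}.
\]
By Proposition \ref{prop:scalar} (ii), $F((a_e))$ is a scalar on the vectors of coordinate sum $0$. It also kills ${}^t(1,\dots,1)$. So it is a multiple of the orthogonal projection onto that hyperplane, and
\begin{equation}\label{eq:offdiag}
\text{all off-diagonal entries of $F((a_e))$ are equal.}
\end{equation}

Choose a totally imaginary number field $L\subset k$ on which $c$ is not zero. Compose $c$ with a $\Q$-linear map $\Q_\ell\to\R$ so that it stays nonzero on $L$. From now on $c$ is this real-valued map. Property \eqref{eq:offdiag} is preserved.

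(step 2) \emph{Choice of a word.}
Take a finite set $\Sigma$ of primes of $L$ that contains all primes of norm at most $n+1$, and such that $c$ is not zero on the $\Sigma$-units. For $\fp\in\Sigma$ let $\varpi_\fp$ generate a positive power of $\fp$. We call the $\varpi_\fp$ and a system of fundamental units the \emph{letters}. They generate a subgroup of finite index in the $\Sigma$-units, so $c$ is nonzero on some word of $n$ letters.

A \emph{run} of a word is a maximal block of equal consecutive letters. Among the words with $c\ne0$, choose one with the largest number $m$ of runs. Let $p_1,\dots,p_m$ be the letters of its runs, so that $p_j\ne p_{j+1}$ and $1\le m\le n$. Put
\[
P(x)=F(x)_{0,m}-F(x)_{0,n+1}.
\]
By \eqref{eq:offdiag} and Theorem \ref{thm:hasse}, $P$ vanishes on all admissible systems.

(step 3) \emph{Vanishing on a path.}
For integers $d_1,\dots,d_m\ge0$ define $x$ by $x_{\{j-1,j\}}=p_j^{d_j}$ for $1\le j\le m$, and $x_e=1$ on the other edges. We claim that $P(x)=0$.

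Let $\fp\in\Sigma$. The edges $\{j-1,j\}$ with $p_j=\varpi_\fp$ are pairwise disjoint. Together with the remaining single vertices, they divide $\{0,\dots,n+1\}$ into at most $n+2$ blocks. Number the blocks from $1$, and let $b(i)$ be the number of the block containing $i$. For $e=\{i,j\}$ put $g_\fp(e)=\min(b(i),b(j))$ if $b(i)\ne b(j)$, and $g_\fp(e)=n+3$ otherwise. For an integer $D\ge1$ put
\[
\alpha_e=x_e\prod_{\fp\in\Sigma}\varpi_\fp^{\,Dg_\fp(e)} .
\]
This system is admissible. At $\fp\in\Sigma$, take $\beta_i=\varpi_\fp^{Db(i)}$, and add $\varpi_\fp^{D(n+3)+d_j}$ to $\beta_j$ whenever $p_j=\varpi_\fp$. At $\fp\notin\Sigma$, take $n+2$ distinct residues.

So $P(\alpha)=0$ for all $D\ge1$. Since $P(\alpha)$ is a polynomial in $D$, it vanishes at $D=0$ as well.

(step 4) \emph{Computation of $P(x)$.}
Write $B_j=B_{\{j-1,j\}}$. Then
\[
F(x)=\sum_{1\le j_1,\dots,j_n\le m}d_{j_1}\cdots d_{j_n}\,c(p_{j_1},\dots,p_{j_n})\,B_{j_1}\cdots B_{j_n},
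\]
and the column of index $n+1$ is zero. The $(0,m)$ entry of $B_{j_1}\cdots B_{j_n}$ vanishes unless $j_1=1$, $j_n=m$ and $|j_{i+1}-j_i|\le1$ for all $i$.

In such a sequence, each change of index starts a new run of the word $(p_{j_1},\dots,p_{j_n})$. If $c$ is nonzero on this word, there are at most $m-1$ changes by the choice of $m$. So the sequence is non-decreasing, and the entry equals $(-1)^m2^{n-m}$. Therefore
\[
P(x)=(-1)^m2^{n-m}\sum_{\substack{n_1+\dots+n_m=n\\ n_j\ge1}}c(\underbrace{p_1,\dots,p_1}_{n_1},\dots,\underbrace{p_m,\dots,p_m}_{n_m})\,d_1^{n_1}\cdots d_m^{n_m}.
\]
This is a nonzero polynomial in the $d_j$, which contradicts (step 3).
\end{proof}

\section{Configurations whose differences are products of primes}

In this section and the next we fix $L,r,n$ and an admissible $\alpha$. A form may take arbitrary values on large primes. So we use only configurations whose differences are made of $\alpha$ and of primes of one size $y$. We show that any $2n$ of these primes can be prescribed, and that the number of such configurations then depends asymptotically only on their archimedean positions.

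\subsection{Notation and statement}

Put $d=[L:\Q]$ and $V=L\otimes\R$. Let $|v|$ be the largest absolute value of $v\in V$ at the infinite places, and normalize the Haar measure so that $\OO$ has covolume $1$. Let $\OO^*$ be the inverse different. Put $\ee(v)=\exp(2\pi i\operatorname{Tr}v)$ and $\hat f(\theta)=\sum_{x\in\OO}f(x)\ee(\theta x)$. Functions on $\OO$ are extended by zero to $L$.

Let $U=\{u\in V:|u|<\delta\}$. We take $\delta$ so small that $\exp$ is injective on $2U$ and $1$ is the only unit in $\exp(2U)$. Put
\[
\MM=\{\tau\in V^E:\ (\alpha_e\exp\tau_e)\text{ is the system of differences of a point of }V^{r+1}\}.
\]
This is a submanifold of $V^E$. It is not empty because $L$ is totally imaginary. Fix $\tau^0\in\MM$ and an integer
\[
\nu_0>11n+2+\max_e|\tau^0_e|/\delta .
\]
We call the elements of $S_0=E\times\{1,\dots,\nu_0\}$ \emph{slots}. For a set $S$ of slots, $S_e$ is its part above $e$. We say that $S$ is \emph{balanced} if all $S_e$ have the same size $\nu$, with $\nu_0-n\le\nu\le\nu_0$.

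Let $y\to\infty$ and put $\LL=\log y$. Let $\PP$ be the set of prime elements of $\OO$ of the form $\pi=y\exp u(\pi)$ with $u(\pi)\in U$. They are pairwise coprime, of norm $\asymp y^d$.

We use Mitsui's prime number theorem (\cite{Mit}; for this form see \cite[\S1.2]{Kai}). Let $A>0$, let $\Nm\fq\le\LL^A$, and let $x$ be prime to $\fq$. The sum of $\log\Nm\pi$ over the prime elements $\pi\equiv x\bmod\fq$ in a convex set $C\subset\{|v|\ll y\}$ is
\[
c_L\operatorname{vol}(C)/\varphi(\fq)+O_A(y^d\LL^{-A}),\qquad c_L>0 .
\]
Distribute the elements of $\PP$ independently and uniformly at random into sets $\PP_s$, $s\in S_0$. There are $y^{O(1)}$ intersections of $\PP$ with a lattice box and a residue class to a modulus of norm at most $y$. By Hoeffding's inequality, some distribution divides the weights $\log\Nm\pi$ on all of them equally, up to $O(y^{3d/4})$. Fix such a distribution. Then, with $\omega(\pi)$ a suitable constant times $\log\Nm\pi$, partial summation gives
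\begin{equation}\label{eq:pnt}
\sum_{\substack{\pi\in\PP_s\\ \pi\equiv x\ (\fq)}}\omega(\pi)\Psi(\pi/y)=\frac{y^d}{\varphi(\fq)}\int_V\Psi+O_A\bigl(y^d\LL^{-A}\|\Psi\|_{C^1}\bigr)
\end{equation}
for smooth $\Psi$ supported in $\exp U$.

Let $S$ be balanced. For $\pi=(\pi_s)\in\prod_{s\in S}\PP_s$ put
\[
x(\pi)_e=\alpha_e\prod_{s\in S_e}\pi_s .
\]
We call $\pi$ a \emph{solution} if $x(\pi)$ is the system of differences of a configuration in $L$.

Fix a countable dense set of \emph{test functions} in $C_c^\infty(U)$, containing a nonzero function $\psi_0\ge0$. Let $I\subset S$ with $|I|\le2n$, and let $\psi=(\psi_s)_{s\in S-I}$ be test functions. Let $\Psi_e$ be the density of the image of the measure $\prod_{s\in S_e-I}\psi_s(\log v_s)\,dv_s$ under the product map to $V$. It is smooth, with compact support in $V^\times$. For $u_I\in\overline U^I$ put $q_e=\exp\sum_{s\in I_e}u_s$ and
\begin{equation}\label{eq:I}
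\II(u_I,\psi)=\int_{b\in V^{r+1},\ b_0=0}\ \prod_e\frac1{\Nm q_e}\Psi_e\Bigl(\frac{b_e}{\alpha_eq_e}\Bigr)\,db .
\end{equation}

\begin{prop}\label{prop:count}
There are a constant $\mathfrak S>0$ and subsets $\BB_s\subset\PP_s$, obtained by deleting at most $y^{1/2}$ primes, with the following property. For every $S,I,\psi$ as above, and uniformly for $\pi_I\in\prod_{s\in I}\BB_s$,
\[
\sum_{\pi}\ \prod_{s\in S-I}\omega(\pi_s)\psi_s(u(\pi_s))=y^{d(\nu r-|I|)}\bigl(\mathfrak S\,\II(u(\pi_I),\psi)+o(1)\bigr).
\]
The sum is over the solutions $\pi\in\prod_{s\in S}\BB_s$ that extend $\pi_I$.
\end{prop}

\subsection{Products of primes in residue classes}

Let $S'$ be a set of at least $8n+2$ slots, with test functions $\psi_s$. Let $\Psi$ be the corresponding density, and put
\[
X=y^{|S'|},\qquad f(x)=\sum_{\substack{\pi_s\in\PP_s\ (s\in S')\\ \prod\pi_s=x}}\ \prod_{s\in S'}\omega(\pi_s)\psi_s(u(\pi_s)).
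\]
This sum has at most one term, so $|f|\ll\LL^{|S'|}$.

For $\eta\in L/\OO^*$ let $\fq(\eta)\subset\OO$ be its annihilator. We compare $f$ with a truncated Ramanujan expansion, as in Heath-Brown \cite{HB}:
\[
f^\sharp(x)=\Psi(x/X)\Lambda_R(x),\qquad\Lambda_R(x)=\sum_{\Nm\fq(\eta)\le R}\frac{\mu(\fq(\eta))}{\varphi(\fq(\eta))}\,\ee(\eta x).
\]
Note that $|\Lambda_R|\ll R$.

\begin{lem}\label{lem:unif}
Let $R$ be a fixed positive power of $\LL$, and put $h=f-f^\sharp$. There is a set of at most $\LL^{O(1)}$ \emph{exceptional} primes with the following property. Let $Q$ be a product of at most $2n$ distinct non-exceptional primes from the sets $\PP_s$ with $s\notin S'$. Then for all $\theta\in V$,
\begin{equation}\label{eq:unif}
\sum_{\xi\in Q^{-1}\OO^*/\OO^*}|\hat h(\theta+\xi)|^2\ll X^{2d}/R .
\end{equation}
\end{lem}

\begin{proof}
(step 1) \emph{Minor arcs.}
The left side of \eqref{eq:unif} equals
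\begin{equation}\label{eq:classes}
\Nm Q\sum_{x_0\bmod Q}\Bigl|\sum_{x\equiv x_0}h(x)\ee(\theta x)\Bigr|^2 .
\end{equation}
So \eqref{eq:unif} holds unless an inner sum, formed with $f$ or $f^\sharp$ in place of $h$, exceeds $X^d/(R\Nm Q)$. We claim that in this case
\begin{equation}\label{eq:major}
\theta\in\eta+\beta+Q^{-2}\OO^*,\qquad\eta\in q^{-1}\OO^*,\quad|\beta|\le\LL^{C}/X,
\end{equation}
for a positive integer $q\le\LL^C$ and a constant $C$ independent of $Q$ and $\theta$. For $f^\sharp$ this follows by applying Poisson summation to each of the $O(R^2)$ terms of $\Lambda_R$.

For $f$, the class $x_0$ must be prime to $Q$. Divide $S'$ into two nearly equal parts, write $x=x_1x_2$ accordingly, and fix the classes of $x_1$ and $x_2$ modulo $Q$. There are at most $\Nm Q$ pairs of classes with product $x_0$. Write $x_i=x_i^0+Qz_i$ with $|z_i|\ll Z_i$, where $Z_i\ge y$ and $Z_1Z_2\asymp X/|Q|^2$. For one pair of classes we get
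\[
\Bigl|\sum_{z_1,z_2}c_1(z_1)c_2(z_2)\,\ee(\theta Q^2z_1z_2)\Bigr|\ge\LL^{-O(1)}(Z_1Z_2)^d,\qquad|c_i|\le1 .
\]
Let $o_1,\dots,o_d$ be a $\Z$-basis of $\OO$. Restrict $z_1$ to a suitable coset of $\Z$ and $z_2$ to a suitable coset of $\Z o_j$. This gives a bilinear sum in two integer variables, with frequency $\gamma_j=\operatorname{Tr}(\theta Q^2o_j)$ and of size at least $\LL^{-O(1)}Z_1Z_2$.

If $|\gamma_j-p/q_j|\le q_j^{-2}$ with $(p,q_j)=1$, Vinogradov's bilinear estimate \cite[Ch.~13]{IK} bounds such a sum by
\[
\ll Z_1Z_2\Bigl(\frac1{q_j}+\frac1{Z_1}+\frac1{Z_2}+\frac{q_j}{Z_1Z_2}\Bigr)^{1/2}\log(2q_jZ_1Z_2).
\]
Choose $p/q_j$ by Dirichlet's theorem, with denominator bound $Z_1Z_2$ divided by a large power of $\LL$. Then $q_j\le\LL^{O(1)}$, and $q_j\gamma_j$ is within $\LL^{O(1)}/(Z_1Z_2)$ of an integer. With $q=\prod q_j$, the element $q\theta Q^2$ is therefore within $\LL^{O(1)}/(Z_1Z_2)$ of $\OO^*$. Since $q$ is prime to $Q$, we obtain \eqref{eq:major}.

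(step 2) \emph{The large sieve.}
By \eqref{eq:classes}, a change of $\beta$ by $\LL^{-C'}/X$ is harmless when $C'$ is large. So we may assume that $\theta_0=\eta+\beta$ lies in a fixed set of $\LL^{O(1)}$ points. It suffices to prove, for these points,
\[
\sum_{\xi\in Q^{-2}\OO^*/\OO^*}|\hat h(\theta_0+\xi)|^2\ll X^{2d}/R .
\]
The points $\xi$ arising from all possible $Q$ are separated by $\gg y^{-8n}\ge1/X$ in $V/\OO^*$. For points separated by $\gg1/X$, the large sieve inequality for a lattice \cite{Hux} gives
\[
\sum_{\xi}|\hat h(\theta_0+\xi)|^2\ll X^d\sum_x|h(x)|^2\ll X^{2d}\LL^{O(1)} .
\]
Attach to each $\xi\ne0$ one prime of $\PP$ dividing $\fq(\xi)$. Call a prime exceptional if, for some $\theta_0$, the points attached to it contribute more than $X^{2d}/R$ to this sum. There are at most $\LL^{O(1)}$ such primes. If $Q$ has no exceptional factor, its points $\xi\ne0$ contribute at most $2nX^{2d}/R$.

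(step 3) \emph{The point $\xi=0$.}
Apply \eqref{eq:pnt} to each variable in turn. For any $A$ we get
\[
\hat f(\eta+\beta)=\frac{\mu(\fq(\eta))}{\varphi(\fq(\eta))}X^d\int_V\Psi(v)\ee(X\beta v)\,dv+O(X^d\LL^{-A}).
\]
By Poisson summation, the transform of $f^\sharp$ at $\eta+\beta$ satisfies the same formula if $\Nm\fq(\eta)\le R$, and is negligible otherwise. Since $\varphi(\fq)\gg(\Nm\fq)^{1/2}$, we have $|\hat h(\theta_0)|^2\ll X^{2d}/R$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}

Put $Q_e=\prod_{s\in I_e}\pi_s$ and $Q=\prod_eQ_e$. Let $f_e$ be the function $f$ for the slots $S_e-I$. If the free primes run over the full sets $\PP_s$, the sum in the proposition is
\begin{equation}\label{eq:graph}
\sum_{b}\ \prod_ef_e\Bigl(\frac{b_e}{\alpha_eQ_e}\Bigr),
\end{equation}
where $b$ runs over $\OO^{r+1}$ modulo common translations. Put
\[
Y=y^{d\nu r}/\Nm Q\asymp y^{d(\nu r-|I|)}.
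\]
We first assume that no factor of $Q$ is exceptional in the applications of Lemma \ref{lem:unif} below.

(step 1) \emph{Replacing $f_e$ by $f_e^\sharp$.}
As in the usual counting lemma for graphs, we treat one edge at a time, with a parameter $R_e$ for each edge.

Consider the error at $e=\{i,j\}$. Normalize a third coordinate of $b$ to be $0$. Write $Q=Q_eQ_0Q_1Q_2$. Here $Q_1$ comes from the other edges at $i$, $Q_2$ from the other edges at $j$, and $Q_0$ from the edges disjoint from $e$.

Fix the coordinates other than $b_i,b_j$. There are $O(y^{d\nu(r-2)}/\Nm Q_0)$ relevant choices. Fix also the common class of $b_i$ and $b_j$ modulo $\alpha_eQ_e$, for which there are $O(\Nm Q_e)$ choices. What remains is a sum
\[
\sum_{z,z'}A_1(z)A_2(z')h(z'-z)=\int_{V/\OO^*}\hat A_1(\theta)\hat A_2(-\theta)\hat h(\theta)\,d\theta ,
\]
where $d\theta$ has total mass $1$. The functions $A_1$ and $A_2$ are supported in $|z|\ll X$, and in one class modulo $Q_1$ and $Q_2$ respectively. They satisfy $\|A_1\|_\infty\|A_2\|_\infty\le D$, where $D$ is the product of the sup norms on the other edges.

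The function $|\hat A_1|$ has periods $Q_1^{-1}\OO^*$, and $|\hat A_2|$ has periods $Q_2^{-1}\OO^*$. Average the integral over $\theta\mapsto\theta+\xi_1+\xi_2$, with $\xi_1\in Q_1^{-1}\OO^*/\OO^*$ and $\xi_2\in Q_2^{-1}\OO^*/\OO^*$. Its absolute value is at most
\[
\frac1{\Nm(Q_1Q_2)}\int\sum_{\xi_1,\xi_2}|\hat A_1(\theta+\xi_2)|\,|\hat A_2(-\theta-\xi_1)|\,|\hat h(\theta+\xi_1+\xi_2)|\,d\theta .
\]
Since $Q_1$ and $Q_2$ are coprime, Lemma \ref{lem:unif} applies with modulus $Q_1Q_2$. By the Cauchy--Schwarz inequality and Parseval's identity, the last expression is
\[
\ll\frac{X^dR_e^{-1/2}\|A_1\|_2\|A_2\|_2}{\Nm(Q_1Q_2)^{1/2}}\ll\frac{DX^{2d}R_e^{-1/2}}{\Nm(Q_1Q_2)} .
\]
As $X^d\asymp y^{d\nu}/\Nm Q_e$, the total error at $e$ is $O(DR_e^{-1/2}Y)$. Now $D$ is bounded by a power of $\LL$ that depends only on the parameters of the edges already treated. So we can choose the $R_e$ successively as powers of $\LL$ in such a way that all errors are $o(Y)$.

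(step 2) \emph{The main term.}
We have $\Lambda_R(Q_ex)=\Lambda_R(x)$, because the primes of $Q_e$ have norm larger than $R$. After expanding the $\Lambda_{R_e}$, the summand consists of $\LL^{O(1)}$ terms. Each is a smooth function of $b/y^\nu$ times a bounded function that is periodic modulo an ideal of norm at most $y^{2nd}\LL^{O(1)}$. By Poisson summation and the Chinese remainder theorem, \eqref{eq:graph} equals
\[
y^{d(\nu r-|I|)}\,\mathfrak S_R\,\II(u(\pi_I),\psi)+o(Y),
\]
where $\mathfrak S_R$ is the mean value of $\prod_e\Lambda_{R_e}(b_e/\alpha_e)$.

The number $\mathfrak S_R$ is a sum over systems of squarefree ideals $(\fq_e)$ with $\Nm\fq_e\le R_e$, and each term is a product of local factors. Let $\fp$ be prime to all $\alpha_e$, and let $E'$ be the set of edges with $\fp\mid\fq_e$. The factor at $\fp$ is $(1-\Nm\fp)^{-|E'|}$ times the number of nowhere zero flows on the graph $E'$ with values in $\OO/\fp$.

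For $E'$ empty this factor is $1$. Otherwise it vanishes unless $E'$ contains a cycle. In that case the space of flows has dimension at most $|E'|-2$, so the factor is $O(\Nm\fp^{-2})$. Hence the complete series converges absolutely, and $\mathfrak S_R$ tends to
\[
\mathfrak S=\prod_\fp\bigl(1-\Nm\fp^{-1}\bigr)^{-|E|}\operatorname{vol}\{b\in\OO_\fp^{r+1}:v_\fp(b_e)=v_\fp(\alpha_e)\text{ for all }e\}.
\]
This is positive because $\alpha$ is admissible.

(step 3) \emph{Deleting the exceptional primes.}
There are countably many triples $(S,I,\psi)$, and each has at most $\LL^{O(1)}$ exceptional primes. Delete those of the first $j(y)$ triples, where $j(y)\to\infty$ so slowly that at most $y^{1/2}$ primes are deleted. This defines the $\BB_s$.

For a given deleted prime, only $O(Yy^{-d})$ of the $b$ in \eqref{eq:graph} have a difference divisible by it. Each has weight $\LL^{O(1)}$. So restricting the free primes to the $\BB_s$ changes the sum by $o(Y)$. \qed

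\section{Proof of the Hasse principle}

A function on a product of sets is said to have \emph{order} at most $n$ if it is a sum of functions, each depending on at most $n$ coordinates.

\subsection{The archimedean statement}

For a set $S$ of slots and $u\in V^S$, put $\tau(u)_e=\sum_{s\in S_e}u_s$.

\begin{lem}\label{lem:arch}
Let $n\ge0$. Let $\MM'$ be a translate of $\MM$ containing a point $\tau'$ with $|\tau'_e|<(|S_e|-4n)\delta$ for all $e$. If a smooth function $g$ on $U^S$ has order at most $n$ and vanishes on $\tau^{-1}(\MM')$, then $g=0$.
\end{lem}

\begin{proof}
First, no nonzero polynomial on the real vector space $V^E$ vanishes on a nonempty open part of $\MM$. Indeed, such a polynomial gives a polynomial relation among the functions $\log\iota(b_e)$, where $\iota$ runs over the $d$ embeddings of $L$. Since $V\otimes_\R\mathbf{C}=\mathbf{C}^d$, the relation still holds when the $\iota(b)$ are independent complex variables. Analytic continuation around the distinct hyperplanes $\iota(b_e)=0$ adds to these logarithms an arbitrary element of $(2\pi i\Z)^{d|E|}$. So the polynomial is zero.

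We use induction on $n$. For $n=0$ the function $g$ is constant, and it vanishes at the point $u_s=\tau'_e/|S_e|$ ($s\in S_e$).

Let $n\ge1$. Take two slots above the same edge, and elements of $U$ with $u_1+u_2=u_1'+u_2'$. The difference
\[
g(u_1,u_2,\cdot)-g(u_1',u_2',\cdot)
\]
has order at most $n-1$ in the other slots. It satisfies the hypothesis for $n-1$, with $\MM'$ translated by $-u_1-u_2$ on that edge. So it is zero.

Hence the derivatives of $g$ along $\ker\tau$ vanish. The fibres of $\tau$ in $U^S$ are convex, so $g=g_0\circ\tau$. Each derivative of $g_0$ of order $n+1$ is a derivative of $g$ in $n+1$ different slots, and thus vanishes. So $g_0$ is a polynomial. It vanishes on $\MM'$ near $\tau'$, hence $g_0=0$.
\end{proof}

\subsection{A maximum argument}

Let $P$ be as in Theorem \ref{thm:hasse}.

\begin{prop}\label{prop:max}
For large $y$ and every balanced $S$, we have $P(x(\pi))=0$ for all $\pi\in\prod_{s\in S}\BB_s$.
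\end{prop}

\begin{proof}
Suppose that this fails for one $S$ and a sequence $y\to\infty$. For each such $y$ choose a point $\pi^*$ where $|P(x(\pi))|$ is largest, and put
\[
\Phi(\pi)=P(x(\pi))/P(x(\pi^*)).
\]
Then $|\Phi|\le1=\Phi(\pi^*)$, and $\Phi$ vanishes on the solutions. By multilinearity it has order at most $n$.

A polynomial function of degree at most $n$ on $\{0,1\}^S$ is determined by its values at the points with at most $n$ nonzero coordinates. So there are integers $m_J$, independent of $y$, such that for any two points $\pi,\pi'$
\begin{equation}\label{eq:interp}
\Phi(\pi')=\sum_{|J|\le n}m_J\,\Phi(\pi'_J,\pi_{S-J}).
\end{equation}
Give $\prod\BB_s$ the probability measure with weights proportional to $\prod_s\omega(\pi_s)\psi_0(u(\pi_s))$. We show that for each $J$ with $|J|\le n$, the mean of $\Phi(\pi_J^*,\pi_{S-J})$ tends to $0$. Averaging \eqref{eq:interp} over $\pi$ with $\pi'=\pi^*$ then gives a contradiction.

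(step 1) \emph{Passage to the limit.}
Fix $J$. Applying \eqref{eq:interp} with a fixed second point, we can write
\[
\Phi(\pi_J^*,\pi_{S-J})=\sum_{I\subset S-J,\ |I|\le n}C_I(\pi_I),
\]
where the $C_I$ are bounded independently of $y$.

Let $dv$ also denote the Haar measure of $V$ transported to $U$ by the logarithm. Pass to a subsequence along which $u(\pi^*_J)$ tends to some $u_J\in\overline U^J$, and the measures
\[
y^{-d|I|}\sum_{\pi_I}C_I(\pi_I)\prod_{s\in I}\omega(\pi_s)\cdot(\text{unit mass at }u(\pi_I))
\]
converge vaguely on $U^I$. By \eqref{eq:pnt} their limits have the form $c_I\,dv_I$, with $c_I$ bounded and measurable. Put $g=\sum_Ic_I$ on $U^{S-J}$. The mean in question tends to a constant times $\int g\prod\psi_0\,dv$. So it suffices to show that $g=0$ almost everywhere.

(step 2) \emph{The limit vanishes on the archimedean solutions.}
Put
\[
Z=\{u\in U^{S-J}:\tau(u_J,u)\in\MM\}.
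\]
The map $u\mapsto(\exp\tau(u_J,u)_e)_e$ is a submersion. So \eqref{eq:I} has the form $\II(u_J,\psi)=\int_Z\prod\psi_s\,d\mu_Z$, where $\mu_Z$ has a smooth positive density on the manifold $Z$.

Sum $\Phi$ over the solutions extending $\pi^*_J$, with weights $\prod_{s\notin J}\omega(\pi_s)\psi_s(u(\pi_s))$. The result is $0$. In the term $C_I$, fix $\pi_I$ and apply Proposition \ref{prop:count} with the prescribed slots $J\cup I$. The errors are uniform and the $C_I$ are bounded. Dividing by $\mathfrak S\,y^{d(\nu r-|J|)}$ and passing to the limit, we get
\[
0=\sum_I\int c_I(u_I)\prod_{s\in I}\psi_s(u_s)\ \II\bigl((u_J,u_I),\psi\bigr)\,dv_I=\int_Zg\prod_{s\notin J}\psi_s\,d\mu_Z .
\]
The second equality is Fubini's theorem. Since the test functions are dense, $g=0$ almost everywhere on $Z$.

(step 3) \emph{Smoothing.}
Convolve $g$ along $\ker\tau$ with a smooth probability density supported in a ball of small radius $\varepsilon$. The projection of $\ker\tau$ to each $V^I$ is onto. So the result $g_\varepsilon$ is smooth and of order at most $n$, on the product of the balls of radius $\delta-\varepsilon$. It vanishes on $Z$ by (step 2).

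Every edge has at least $\nu-n$ slots in $S-J$, and
\[
\Bigl|\tau_e^0-\sum_{s\in J_e}u_s\Bigr|\le|\tau^0_e|+n\delta<(\nu-5n)(\delta-\varepsilon)
\]
for small $\varepsilon$. Lemma \ref{lem:arch}, with radius $\delta-\varepsilon$, gives $g_\varepsilon=0$. Letting $\varepsilon\to0$, we get $g=0$ almost everywhere.
\end{proof}

\subsection{Removal of the auxiliary primes}

\begin{proof}[Proof of Theorem \ref{thm:hasse}]
Take $y$ large and fix one $\pi_s\in\BB_s$ for each $s\in S_0$. By multilinearity there are real numbers $p_I$ such that, for every $S\subset S_0$,
\[
P\Bigl(\bigl(\alpha_e\textstyle\prod_{s\in S_e}\pi_s\bigr)_e\Bigr)=\displaystyle\sum_{I\subset S,\ |I|\le n}p_I,\qquad p_\emptyset=P(\alpha).
\]
The average of this expression over the balanced $S$ with $\nu$ slots above each edge is
\[
\sum_{|I|\le n}p_I\prod_e\binom{\nu}{|I_e|}\Big/\binom{\nu_0}{|I_e|}.
\]
This is a polynomial in $\nu$ of degree at most $n$. By Proposition \ref{prop:max} it vanishes at the $n+1$ values $\nu=\nu_0-n,\dots,\nu_0$, so it vanishes identically. Its value at $\nu=0$ is $P(\alpha)$.
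\end{proof}

\section{Examples}

\paragraph{Example 6.1 (class two).}
Let $\sigma\in G_2-G_3$. Then the form $c$ of Section 3 is alternating. For $r=2$ and $a=(0,1,\lambda)$ we have
\[
F((a_e))=c(\lambda-1,\lambda)\,[B_{\{1,2\}},B_{\{0,2\}}],
\]
and this commutator is not a scalar on $W$. So if $\sigma$ fixes $\HH_1(k)$, then $c$ is a Steinberg symbol with values in $\Z_\ell$. By Garland's theorem \cite{Gar}, $K_2$ of a number field is a torsion group, so $c=0$. Hence the Gauss curves already give $k^{(2)}$. Theorem \ref{thm:hasse} plays the part of Garland's theorem in all higher degrees.

\paragraph{Example 6.2 (constructible numbers).}
Let $\ell=2$ and $k=\Q(\mu_{2^\infty})$. Then $k(2)$ is the field of complex numbers constructible by ruler and compass. So this field is generated by the $2$-power torsion of the Jacobians of the curves $w^{2^j}=\prod(z-a_i)$ with $a_i\in k$. It contains, for instance, the infinite $2$-class field tower of $\Q(\sqrt{-3\cdot5\cdot7\cdot11\cdot13\cdot17\cdot19})$ found by Golod and Shafarevich.

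\medskip
The first example does not extend to all classes.

\begin{prop}\label{prop:gauss}
Let $\ell$ be odd and $k=K(\mu_{\ell^\infty})$ for a number field $K$. Then $\HH_1(k)\ne k(\ell)$.
\end{prop}

\begin{proof}
For $r=2$ the module $W$ is free of rank $2$. So the $\rho_a$ together give a continuous representation of $G$ in $GL_2$ over the commutative profinite ring $\prod_a\Z_\ell[[T]]$. The group $G$ is free of infinite rank. By Zubkov's theorem \cite{Zub}, a non-abelian free pro-$\ell$ group has no faithful representation of this kind for odd $\ell$. By Proposition \ref{prop:burau} (ii), an element of the kernel fixes $\HH_1(k)$.
\end{proof}

We do not know whether the main theorem remains true with the single exponent $N=\ell$, that is, for the hyperelliptic curves when $\ell=2$ and for the pentagonal curves when $\ell=5$.

\end{document}
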